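# Bernstein's theorem in periodic media, and C¹ regularity for strictly convex functionals in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Periodic interface energies have planelike minimizers in every direction. We prove a converse in $\mathbb R^3$: a minimizer that is a graph in some direction, or that merely has one monotone blow-down, lies within a uniformly bounded distance of a plane. This covers periodic Riemannian metrics and a nonlocal perimeter with periodic forcing. The homogenized energy is strictly convex but need not be smooth or uniformly elliptic, so we develop a regularity theory that uses strict convexity alone. The same theory shows that Lipschitz minimizers of every strictly convex functional in the plane are $C^1$.

## 1. Introduction

### 1.1 Periodic media

A *strictly convex integrand* is a convex, positively 1-homogeneous function $\varphi$ on $\mathbb R^3$, positive off the origin, with $\varphi(p+q)<\varphi(p)+\varphi(q)$ for linearly independent $p,q$. We consider three kinds of energies of sets $E\subset\mathbb R^3$.

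* **(L)** $\int_{\partial^*E}a(X,\nu_E)\,d\mathcal H^2$. Here $a(X,p)$ is smooth and positive for $p\neq0$, $\mathbb Z^3$-periodic in $X$ and 1-homogeneous in $p$, and $a(X,p)-c|p|$ is convex in $p$ for some $c>0$. This includes area in any smooth periodic Riemannian metric.
* **(N)** $\iint_{E\times E^c}K(X-Y)+\int_Eg$, where $K(h)=|h|^{-3-\alpha}1_{\{|h|<\sqrt3\}}$ and $0<\alpha<1$. The forcing $g$ is Lipschitz and periodic, with mean zero and sufficiently small supremum norm. This is the energy of Dipierro, Novaga, Valdinoci and Villa [DNVV] with their model kernel $K_1$.
* **(H)** $P_\varphi(E)=\int_{\partial^*E}\varphi(\nu_E)\,d\mathcal H^2$, for an arbitrary strictly convex integrand $\varphi$.

A set is a *minimizer* in an open set if no compactly supported modification lowers its energy. A *class A minimizer* is a minimizer in $\mathbb R^3$ other than $\emptyset$ and $\mathbb R^3$. A *blow-down* of $E$ is an $L^1_{\rm loc}$ limit of $E/R_j$ with $R_j\to\infty$. A set $G$ is *monotone* if, for some unit vector $\nu$, we have $G-\tau\nu\subset G$ for all $\tau>0$.

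**Theorem A.** *For each medium (L), (N) or (H) there is a constant $M$ with the following property. If a class A minimizer $E$ has a monotone blow-down, then for some unit vector $\nu$ and some $c\in\mathbb R$,*
$$\{X\cdot\nu<c\}\subset E\subset\{X\cdot\nu<c+M\}.$$
*In case (H), $E$ is a half-space.*

The hypothesis is clearly necessary. It holds if $\partial E$ is a graph, with no bound on its slope or growth. It also holds if $E+k\subset E$ for a single vector $k\ne0$, or if $E$ is asymptotically flat along one sequence of scales.

**Earlier results.** Planelike minimizers were constructed by Caffarelli and de la Llave [CL] for (L), and in [DNVV] for (N). The converse was known in the following situations.

* For curves in the plane, it is the Morse–Hedlund theorem [He].
* In higher dimensions it was known for minimizers that are ordered with respect to *all* their lattice translates [Mos, Ba, CL, CGN].
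* The Liouville theorems of Avellaneda–Lin [AL] and Moser–Struwe [MS] treat graphs under a growth condition, in media that do not depend on the vertical variable. There the homogenized equation is uniformly elliptic.
* For smooth uniformly elliptic $\varphi$, entire minimal graphs in $\mathbb R^3$ are planes by Jenkins [Je]. This fails in $\mathbb R^5$ [MY].

In a fully periodic medium the homogenized integrand, called the stable norm, typically has a dense set of corners [AB, CGN]. There is then no linearized equation from which to improve flatness. Feldman [Fe] points out that bounded distance from a plane is a difficult open question even for flat minimizers of the periodic one-phase problem.

### 1.2 Strictly convex functionals

**Theorem B.** *Let $F:\mathbb R^2\to\mathbb R$ be strictly convex. Let $u$ be an $L$-Lipschitz minimizer of $\int F(\nabla u)$ in the unit disc. Then $u\in C^1$. On the disc of radius $1/2$, $\nabla u$ has a modulus of continuity that depends only on $F$ and $L$.*

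Whether strict convexity implies $C^1$ regularity is the degenerate form of Hilbert's nineteenth problem; see [M2, §5]. Theorem B settles it in the plane. We do not even assume that $F$ is differentiable.

Let $\mathcal D$ and $\mathcal S$ be the sets where the ellipticity of $F$ fails from below and from above. The previous results were as follows.

* De Silva and Savin [DS] proved $C^1$ regularity if $\mathcal D$ is finite or $\mathcal D\cap\mathcal S=\emptyset$.
* Lacombe and Lamy [LL] proved it if $F\in C^1$ and $\mathcal D\cap\mathcal S$ is finite.
* Lamy and Tione [LT], building on [La], allowed $\mathcal D\cap\mathcal S$ to lie in certain curves. For general $F\in C^1$, they showed that the non-differentiability set of $u$ is $\mathcal H^1$-null.

Theorem B is false without strict convexity, false for strictly monotone fields that are not gradients [LL], and false in dimension four [M1].

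### 1.3 Method and scope

Section 2 shows that a monotone $\varphi$-minimizer has a flat blow-down. It uses convexity of the height of a ridge, which goes back to Bernstein, and a concave envelope in the spirit of [ALL]. The decisive step is Lemma 2, which has no analogue for non-gradient fields.

Section 4 shows that flatness at a large scale controls slopes at small scales. For homogeneous equations, [LT] prove such an estimate with the conjugate function. In a periodic medium we instead exchange pieces of minimizers, in the tradition of Morse and Aubry.

We do not decide whether the hypothesis of Theorem A is automatic in $\mathbb R^3$; it is not in $\mathbb R^4$ [Mg]. We also do not treat kernels of infinite range.

## 2. Monotone minimizers of a strictly convex integrand

In this section the energy is $P_\varphi$. We write $X=(x,z)$ and $x=(t,y)$. The function $F(p)=\varphi(-p,1)$ is strictly convex on $\mathbb R^2$. Affine changes of variables and passage to the complement replace $\varphi$ by another strictly convex integrand. Adding a linear function to $\varphi$ does not change the minimizers.

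We use the following standard facts, proved as for the usual perimeter [Ma].

A minimizer and its complement satisfy volume density estimates. We normalize it so that $E=\operatorname{int}\overline E$; then $\mathcal H^2(\partial E\setminus\partial^*E)=0$. Minimizers are compact in $L^1_{\rm loc}$, and their boundaries converge locally in the Hausdorff sense.

A set $S$ is a *subminimizer* if removing a bounded set does not lower its energy. By submodularity, this means that $P_\varphi(G\cup S)\le P_\varphi(G)$ whenever $S\setminus G$ is bounded. Subminimizers are closed under countable unions and $L^1_{\rm loc}$ limits. They satisfy the lower density estimate at every point of their support.

A class A minimizer that is a cylinder is a half-space. Indeed, its cross-section is bounded by disjoint lines, and two adjacent parallel lines can be cancelled (see also [Go]).

**Lemma 1.** *Let $E$ be a class A minimizer, $H$ an open half-space, and $A$ a component of $E\cap H$. Then $A\cup H^c$ is a subminimizer, and $A$ is unbounded.*

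*Proof.* Subtract from $\varphi$ a supporting linear function at the outer normal of $H^c$. The new integrand is nonnegative and vanishes only in that direction. Call its energy $\tilde P$; all energies below are computed in a large ball.

Put $A_1=(E\cap H)\setminus A$. Since $E$ has density $1/2$ at almost every point of $\partial E$, we have $\tilde P(E;H)=\tilde P(A;H)+\tilde P(A_1;H)$. Let $S'\subset A\cup H^c$ be a competitor, and put $A'=S'\cap H$. As $E\cup H^c$ is a subminimizer,
$$\tilde P(A;H)+\tilde P(A_1;H)\le\tilde P(A'\cup A_1;H)\le \tilde P(A';H)+\tilde P(A_1;H).$$
Hence $\tilde P(A\cup H^c)=\tilde P(A;H)\le\tilde P(S')$. If $A$ were bounded, the choice $A'=\emptyset$ would show that $A$ has constant normal in $H$, which is impossible. ∎

A *subsolution* is a Lipschitz function whose subgraph is a subminimizer. By Jensen's inequality, a subsolution minus an affine function attains its maximum over a bounded domain on the boundary. We call this the maximum principle.

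**Lemma 2.** *Let $f$ be concave and Lipschitz on a bounded open interval $I$. If $v(t,y)=tf(y/t)$ locally minimizes $\int F(\nabla v)$ in the sector $\{t>0,\ y/t\in I\}$, then $f$ is affine.*

*Proof.* The measurable selections $\sigma\in\partial F(\nabla v)$ form a weak\* compact convex set. One of them is divergence free. Otherwise the Hahn–Banach theorem gives a test function $\psi$ with $\max_\sigma\int\sigma\cdot\nabla\psi<0$, and this maximum is the derivative of the energy in the direction $\psi$.

Dilations act on the divergence-free selections. By the Markov–Kakutani theorem, we may take $\sigma=\sigma(s)$ with $s=y/t$. Put $h=s\sigma_1-\sigma_2$. The equation $\operatorname{div}\sigma=0$ reads $h'=\sigma_1$, so $h$ is Lipschitz.

Let $\mu=-f''\ge0$ and $p(s)=\nabla v=(f-sf',f')$. Then $dp=(s,-1)\,d\mu$. For $s,s'$ in a set of full measure, and with oriented integrals,
$$F(p(s'))-F(p(s))\ \ge\ \sigma(s)\cdot(p(s')-p(s))=\int_s^{s'}\big[h(s)+(r-s)h'(s)\big]\,d\mu(r).$$
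Summing over fine partitions, in both directions, gives $F(p(s'))-F(p(s))=\int_s^{s'}h\,d\mu$. Therefore, for either order of $s$ and $s'$,
$$
\begin{aligned}
F(p(s'))-F(p(s))-\sigma(s)\cdot(p(s')-p(s))&=\int_s^{s'}\!\!\int_s^r\big(h'(\rho)-h'(s)\big)\,d\rho\,d\mu(r)\\
&\le|I|\,\mu(I)\,\big(\operatorname{ess\,sup}h'-h'(s)\big).
\end{aligned}
$$
The left side is at least $F(p(s))+F(p(s'))-2F\big(\frac{p(s)+p(s')}2\big)$. Choose $s_j$ with $h'(s_j)\to\operatorname{ess\,sup}h'$. Strict convexity gives $\sup_{s'}|p(s')-p(s_j)|\to0$, so $p$ is constant. ∎

Let $E$ be a class A minimizer and $l(x)$ an affine function. A *tongue* is a component $A$ of $E\cap\{z>l\}$, or of $(\mathbb R^3\setminus\overline E)\cap\{z<l\}$, on which $|y|+|z-l|\le C(1+|t|)$ for some $C$.

**Lemma 3.** *Let $A$ be a tongue and $M=\sup_A|z-l|$.*

1. *$M<\infty$.*
2. *There are a convex function $b^+$ and a concave function $b^-$ on $\mathbb R$ such that, over each point $(t,b^\pm(t))$, the set $\overline A$ contains a point with $|z-l|=M$.*
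3. *The projection of $A$ to the $x$-plane is not contained in a half-plane.*

*Proof.* We may assume that $l=0$ and $A\subset\{z>0\}$. Let $w_0\geq0$ be the upper semicontinuous height function of $\overline A\cup\{z\le0\}$. For $\Lambda$ large, put
$$w(x)=\sup_{x'}\big(w_0(x')-\Lambda|x-x'|\big).$$
Its subgraph is a countable union of translates of $A\cup\{z\le0\}$, so $w$ is a subsolution. With a new $C$, it vanishes for $|y|\ge C(1+|t|)$.

(1) By the maximum principle, $t\mapsto\max_yw(t,y)$ is convex. We claim that it is constant. If not, it grows linearly, say as $t\to+\infty$. Enlarge $C$ so that $w=0$ when $t\ge1$ and $|y|\ge Ct$. The maximum principle on trapezoids shows that
$$M_\beta(t)=\max_{|y|\le Ct}\big(w(t,y)-\beta y\big)$$
is convex on $[1,\infty)$ for every $\beta$. Thus $M_\beta(t)/t$ has a finite limit $m(\beta)$, and $m(0)>0$.

Let $w_\infty$ be a limit of $w(R_j\,\cdot)/R_j$ with $R_j\to\infty$. It is a subsolution. The concave envelope of $w_\infty(t,\cdot)$ on $[-Ct,Ct]$ is
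$$v(t,y)=\inf_\beta\big(tm(\beta)+\beta y\big)=tf(y/t).$$
Here $f$ is concave and Lipschitz, $f(\pm C)=0$, and $\max f>0$. Moreover $w_\infty=v$ outside the open sectors on which $v$ is affine.

We show that $v$ is a minimizer. Let $\psi$ be a competitor on a trapezoid $\{t_1<t<t_2,\ |y|<Ct\}$. Replacing $\psi$ by $\max(\psi,w_\infty)$ does not increase the energy, because $w_\infty$ is a subsolution. Taking next the minimum with $v$ does not increase it either, because $v$ is an infimum of affine functions. The resulting function equals $v$ outside the affine sectors. On each of those sectors, Jensen's inequality shows that its energy is at least that of $v$.

So $v$ is a minimizer, contradicting Lemma 2. Hence $\max_yw(t,y)=M<\infty$ for all $t$.

(2) The closed sets $\{w=M\}$ and $\{w_0=M\}$ coincide. Let $b^+(t)$ and $b^-(t)$ be the largest and smallest $y$ with $w(t,y)=M$. Let $\lambda$ be the affine function that agrees with $b^+$ at $t_1$ and $t_2$. Apply the maximum principle to $w+\varepsilon(y-\lambda(t))$ on a tall rectangle over $[t_1,t_2]$, and let $\varepsilon\downarrow0$. The maximum of $y-\lambda(t)$ over $\{w=M\}$ in this rectangle is then attained at $t_1$ or $t_2$. So $b^+\le\lambda$, and $b^+$ is convex. Likewise $b^-$ is concave.

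(3) Otherwise $w$ vanishes on a half-plane. The supremum of its translates parallel to the edge is a bounded nonconstant subsolution that depends on one variable. But such a subsolution is convex: if it exceeded a chord, replacing it by the chord on a long rectangle would lower the energy. This is a contradiction. ∎

If $E$ is monotone in the direction $e_3$, then $E=\{z<u^-(x)\}$ and $\overline E=\{z\le u^+(x)\}$. Here $u^-$ is lower and $u^+$ is upper semicontinuous, with values in $[-\infty,\infty]$. They agree almost everywhere with a function $u$.

**Proposition 4.** *Let $E$ be such a class A minimizer, with $|u^\pm|\le C(1+|x|)$. Suppose that*
$$u^+\le\beta_0y+C(1+|t|)\ \text{ for }y\ge0,\qquad u^-\ge\beta_0y-C(1+|t|)\ \text{ for }y\le0.$$
*Then $\partial_yu\le\beta_0$ in the sense of distributions.*

*Proof.* Otherwise there are $\beta>\beta_0$ and points $P=(t_0,y_0)$, $Q=(t_0,y_1)$ with $y_0<y_1$ and $u^-(Q)-u^+(P)>\beta(y_1-y_0)$. Choose $c$ so that the functions $l_s=c+\beta y+s(t-t_0)$ satisfy $u^+(P)<l_s(P)$ and $u^-(Q)>l_s(Q)$. Let $O_s=\{u^->l_s\}$. There is a point $Z=(t_0,y_2)$ with $y_2<y_0$ such that the ray $\{t_0\}\times(-\infty,y_2]$ lies in every $O_s$.

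*For some $s$, the points $Z$ and $Q$ lie in different components of $O_s$.* By Lemma 1, the component of $P$ in $\{u^+<l_s\}$ is unbounded. So no loop in $O_s$ winds around $P$. If $Z$ and $Q$ are joined in $O_s$, the change of $\arg(x-P)$ along the path is therefore independent of the path, and locally constant in $s$. For $s\ll0$ the semicircle from $Z$ to $Q$ in $\{t\ge t_0\}$ lies in $O_s$, and for $s\gg0$ the opposite one does. These give the changes $\pi$ and $-\pi$. So the two points cannot be joined for every $s$.

Fix such an $s$, write $l=l_s$, and let $U$ be the component of $Q$ in $O_s$. For large $C'$, the region $\{y\le-C'(1+|t|)\}$ lies in the component of $Z$, while $\{y\ge C'(1+|t|)\}$ misses $O_s$. Hence $A=\{x\in U,\ l<z<u^-\}$ is a tongue. Take $M$ and $b^-$ from Lemma 3, and let $G=\{y<b^-(t)\}$. This set is convex, and $u^+\ge l+M$ on $\partial G$.

*Case 1: $u^+<l+M/2$ at some point of $G$.* The component of this point in $\{u^+<l+M/2\}$ lies in $G$, and it misses a region $\{y\le-C''(1+|t|)\}$. So it is the projection of a tongue below the plane $z=l+M/2$. Lemma 3(2) gives a convex function $a\le b^-$ with $u^-<l+M/2$ on its graph. A convex function below a concave function on $\mathbb R$ is affine. Now any component of $A\cap\{z>l+M/2\}$ is a tongue whose projection misses the line $y=a(t)$. This contradicts Lemma 3(3).

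*Case 2: $u^+\ge l+M/2$ on $G$.* Then $A_0=\{x\in G,\ l<z<l+M/2\}$ lies in $\operatorname{int}\overline E=E$. So $G$ lies in the component of $Z$, and $A_0\cap A=\emptyset$. Since $\partial G\subset\overline U$, the curve $\partial G$ misses $O_s$. The wall $\{x\in\partial G,\ l<z<l+M/2\}$ therefore lies in $\partial E\cap\overline A$. At almost every point of the wall, both $E$ and $A_0$ have density $1/2$, so $A$ has density $0$. This contradicts the lower density estimate for the subminimizer $A\cup\{z\le l\}$. ∎

**Proposition 5.** *Every monotone class A minimizer of $P_\varphi$ has a half-space among its blow-downs.*

*Proof.* Let the direction of monotonicity be $e_3$. The blow-downs form a compact, dilation-invariant family of monotone minimizers whose boundaries contain $0$. By Zorn's lemma it has a minimal nonempty closed invariant subfamily $\mathcal X$. A closed, dilation-invariant property of one member of $\mathcal X$ holds for all members.

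If $e_3\in\partial G$ for some $G\in\mathcal X$, then $[0,e_3]\subset\partial G$ by monotonicity. Blowing up, we see that the upward ray lies in the boundary of one member, hence of all. Otherwise, by compactness, a fixed cone around this ray misses all the boundaries. The same alternative holds for the downward ray. Fix $G\in\mathcal X$.

Suppose that the upward ray lies in $\partial G$. As $\tau\to\infty$, the sets $G-\tau e_3$ decrease to a minimizing cylinder with $0$ on its boundary. So, after a rotation, $G\supset\{y<0\}$. If the downward ray also lies in $\partial G$, then in the same way $G$ is contained in a half-space through $0$, and we are done.

If it does not, then $u^-\ge-C|x|$. Put $l=c-2Cy$, with $c$ so large that $(\mathbb R^3\setminus\overline G)\cap\{z<l\}$ is nonempty. On this set $0\le y\le|t|+c/C$. Its components are thus tongues lying over a half-plane, contradicting Lemma 3(3). The case with the two rays exchanged is symmetric.

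In the remaining case, all members satisfy $|u^\pm|\le C|x|$. Proposition 4, applied in every direction, shows that they are $C$-Lipschitz. Put
$$m(e)=\sup_{\mathcal X}\ \operatorname{ess\,sup}\,\partial_eu .$$
This function is sublinear. For a unit vector $e$, apply Proposition 4 with $\beta_0=\max_{\mathcal X}\max\{u(e),-u(-e)\}$. It gives $\beta_0=m(e)$. So some member has slope $m(e)$ on all of $[0,e]$ or on all of $[-e,0]$. By blow-up and minimality, every member $u$ satisfies
$$u(re)=rm(e)\ \text{ for all }r>0,\qquad\text{or}\qquad u(-re)=-rm(e)\ \text{ for all }r>0.\tag{1}$$

If $m(e)+m(-e)=0$ for some unit vector $e$, then $\partial_eu$ is constant. So $G$ is a cylinder, hence a half-space.

Otherwise, apply (1) to $e$ and $-e$. On each line through $0$, exactly one of the identities $u(x)=m(x)$ and $u(x)=-m(-x)$ holds. By connectedness the same one holds on all lines. But $m$ is the support function of a convex set with nonempty interior. So $u$ minus a linear function has a strict extremum at $0$, contradicting the maximum principle. ∎

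## 3. Three properties of the media

We extend the energy to functions $U$, as a nonnegative measure $e(U)$. In case (L) put $e(U)=a(X,-DU)$, and in case (H) put $e(U)=\varphi(-DU)$. In case (N) put
$$e(U)=\Big(\int c(X,Y)\,(U(X)-U(Y))_+\,dY\Big)dX,$$
$$c(X,Y)=K(X-Y)+\big(g(X)-g(Y)\big)1_{\{X,Y\text{ in the same unit cell}\}}.$$
On each cell the second term integrates to $\int gU$. Since $g$ is small, $K/2\le c\le 3K/2$. Thus $e(E):=e(1_E)$ has the same minimizers as (N).

**(P1)** The map $e$ is sublinear, commutes with integer translations, is unchanged by adding constants, and satisfies $e(U)=\int e(\{U>\tau\})\,d\tau$. Its restriction to a set depends only on $U$ within distance $2$ of that set. If $O$ is open and convex and $\psi$ is bounded, then
$$e(U+\psi1_O)\le e(U+\psi)|_O+e(U)|_{O^c}+\text{error}.$$
The error lives within distance $2$ of both $\partial O$ and $\operatorname{supp}\psi$, and has mass at most $C\|\psi\|_\infty$ in each unit ball.

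These facts follow directly from the definitions. They imply submodularity: $e(U\wedge V)+e(U\vee V)\le e(U)+e(V)$.

**(P2)** There is a strictly convex integrand $\varphi$ with the following property. Let $E_j$ be minimizers in $B_{R_j}(X_j)$, with $R_j\to\infty$. Then a subsequence of $(E_j-X_j)/R_j$ converges in $L^1_{\rm loc}(B_1)$ to a minimizer $G$ of $P_\varphi$. The boundaries converge locally in the Hausdorff sense, and the rescaled measures $e(E_j)$ converge weakly to $\varphi(-D1_G)$.

**(P3)** There is $M_0$ such that every half-space $H$ has a *barrier*. This is a class A minimizer $L$ that agrees with $H$ at distance greater than $M_0$ from $\partial H$, and such that no other class A minimizer nested with $L$ differs from it by a bounded set.

For (H), property (P2) is standard and half-spaces are barriers. We verify (P2) and (P3) for (L) and (N) in Section 6.

## 4. Flatness controls slopes

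For a unit vector $\nu$ and $\lambda>0$, define
$$d_\lambda(\nu,R)=\sup\big\{\big((X-Y)\cdot\nu-\lambda|X-Y|\big)_+:\ X\in E\cap B_R,\ Y\in B_R\setminus E\big\}.$$
This measures how far $E$ is from a Lipschitz subgraph. We call $E$ *$\varepsilon$-flat in $B_R$ with normal $\nu$* if $\{X\cdot\nu<-\varepsilon R\}\subset E\subset\{X\cdot\nu<\varepsilon R\}$ in $B_R$.

**Proposition 6.** *There is $C_0$, depending only on the medium, such that for each $\delta\in(0,1/2)$ there is $\varepsilon(\delta)>0$ with the following property. If $E$ is a minimizer in $B_R$ and is $\varepsilon(\delta)$-flat there with normal $\nu$, then*
$$d_\delta(\nu,R/10)\le C_0\big(1+d_{1/2}(\nu,R)\big).$$

*Proof.* Put $T=1+d_{1/2}(\nu,R)$. Suppose the estimate fails for a fixed $\delta$, along a sequence with $\varepsilon\to0$. Then $C_0T\le2\varepsilon R$, so $R\to\infty$. The constants $C,C_1,C_2$ below depend only on the medium, and $C_0$ is chosen after them.

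**Step 1: a coarse graph.** Choose $k\in\mathbb Z^3$ within distance $1$ of $C_1T\nu$, with $C_1\ge20$ large, and let $N=k\cdot\nu$. Use the oblique coordinates $X=x+zk/N$ with $x\in\nu^\perp$. If $(x,z)\in E$ and $(x',z')\notin E$ lie in $B_R$, then $z-z'\le2|x-x'|+3T$. So the 2-Lipschitz function $u(x')=\sup_{E\cap B_R}(z-2|x-x'|)$ satisfies
$$\{z<u-3T\}\subset E\subset\{z\le u\},\qquad|u|\le\varepsilon R,$$
over the disc $\{|x|<R/2\}$. Over this disc we continue $E$ outside $B_R$ as $\{z<0\}$.

Let $G$ be a relatively compact open subset of the disc, and let $l$ be affine with $|\nabla l|\le6$. We claim that
$$\sup_G\pm(u-l)\le\sup_{\partial G}\pm(u-l)+C_2T.\tag{2}$$
For the plus sign, normalize $\sup_{\partial G}(u-l)=0$. Take a barrier $L\subset\{z<l+C\}$ that contains $E$ within distance $10$ of $\partial G\times\mathbb R$. Let $A$ be the part of $E\setminus L$ over $G$. By submodularity and locality, $e(E\setminus A)+e(L\cup A)\le e(E)+e(L)$. Since $E$ and $L$ are minimizers, $L\cup A$ is a class A minimizer. By (P3), $A$ is null, and (2) follows. The minus sign is symmetric.

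**Step 2: a thin ridge.** Let $\beta=\delta/2$ and $\kappa=(C_0-3)T/2$. The failure of the estimate gives $P,Q\in\{|x|<R/8\}$ with
$$u(Q)-u(P)>\beta|Q-P|+2\kappa .$$
In particular $|Q-P|\le2\varepsilon R/\beta$. Choose coordinates $x=(t,y)$ with $P=0$ and $Q$ on the positive $y$-axis. Let $D$ be the disc of radius $R/4$ about $P$.

Put $l_s=u(P)+\kappa+\beta y+st$ and $w_s=u-l_s$. Then $w_s(P)=-\kappa$ and $w_s(Q)>\kappa$. Also $w_s(Z)>0$ at $Z=(0,-4\varepsilon R/\beta)$.

If $\kappa>C_2T$, then by (2) no loop in $D\cap\{w_s>0\}$ winds around $P$. For $s=-5$, the points $Z$ and $Q$ are joined in this set by three sides of a square in $\{t\ge0\}$. For $s=5$ they are joined on the other side. As in Proposition 4, they lie in different components for some $|s|\le5$.

Fix this $s$, and write $l=l_s$, $w=w_s$ and $q=\nabla l$. Then $\beta\le|q|\le6$ and $|w+q\cdot x|\le3\varepsilon R$. The set $D\cap\{q\cdot x<-3\varepsilon R\}$ lies in the component of $Z$. Hence the component $\mathcal U$ of $Q$ in $D\cap\{w>0\}$ lies in the strip $\{|q\cdot x|\le3\varepsilon R\}$. If $\kappa>2C_2T$, then by (2) the component of $Q$ in $D\cap\{w>\kappa/2\}$ reaches $\partial D$.

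Rotate the coordinates so that $q=(0,|q|)$. Fix a small $\theta>0$, and let
$$\Omega=(R/16,R/8)\times(-\theta R,\theta R),\qquad\Omega'=(R/20,R/6)\times(-2\theta R,2\theta R).$$
After reflecting $t$ if necessary, there is a simple polygonal arc $\gamma\subset\mathcal U$ that crosses $\Omega'$ from left to right, with $w>\kappa/2$ on $\gamma$. On $\mathcal U$ we have $|y|=o(R)$.

**Step 3: stacks of translates.** Let $U(X)=N\max\{j\in\mathbb Z:X+jk\in E\}$. Define $V$ and $W$ in the same way from barriers for $\{z<l\}$ and $\{z<l/2\}$. For $C_1$ large, each of these three sets contains its translate by $-k$. Up to errors $CT$, the functions $U,V,W$ equal $u-z$, $l-z$ and $l/2-z$.

For a function $f$ with $f(X+k)=f(X)-N$, put
$$I(f)=\frac1N\,e(f)\big(\Omega\times[0,N)\big)=\frac1N\int_{-N}^0e(\{f>\tau\})(\Omega\times\mathbb R)\,d\tau .$$
The second equality follows from the coarea formula and periodicity. In particular $I(U)=e(E)(\Omega\times\mathbb R)$.

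Let $\psi$ be $k$-periodic, with $|\psi|\le N$, and suppose that $\psi=0$ for $|y|>3\theta R/4$. For $-N<\tau<0$, the sets $\{U+\psi1_{\Omega\times\mathbb R}>\tau\}$ are competitors for $E$. The error in (P1) arises only over the two short sides of $\Omega$. Therefore
$$I(U+\psi)\ge I(U)-C\theta R\,\|\psi\|_\infty.\tag{3}$$
The same holds with $V$ in place of $U$.

**Step 4: an exchange along one flank of the ridge.** Let $V'=V+\kappa/4$ and $f=\min\{(U-V')_+,N\}$. Then
$$U-f=(U\wedge V')\vee(U-N),\qquad V'+f=V'\vee\big(U\wedge(V'+N)\big).$$
Apply submodularity to both maxima and add. The terms $e(U\wedge V')$ cancel, and so do the terms $e(V'\wedge(U-N))=e(U\wedge(V'+N))$. This leaves
$$e(U-f)+e(V+f)\le e(U)+e(V).$$

Since $|U-V-w|\le CT$, we can fix $C_0$ so large that both of the following hold.

* Over the 10-neighbourhood of $\{w=0\}$, we have $f=0$.
* Over the 10-neighbourhood of $\gamma$, we have $w>0$ and $f=N$.

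Define $\Phi$ over $\Omega'$ as follows. On the side of $\gamma$ where $y$ is large, put $\Phi=N$. On the other side, put $\Phi=f$ over $\mathcal U$ and $\Phi=0$ elsewhere. In each ball of radius $4$, the function $\Phi$ coincides with $0$, $N$ or $f$. Hence
$$I(U-\Phi)+I(V+\Phi)\le I(U)+I(V).\tag{4}$$
Moreover $\Phi=0$ for $y<-o(R)$, and $\Phi=N$ for $y>o(R)$. So $\Phi$ increases across the strip, although $U-V$ decreases in $y$ at the large scale.

**Step 5: contradiction with strict convexity.** Let $S=|q|\theta R/4$, and put
$$U^*=(U\vee W)\wedge(U+S),\qquad V^*=(V\wedge W)\vee(V-S).$$
Outside two strips of width $o(R)$,
$$(U^*,V^*)=\begin{cases}(U,V)&\text{for }y<0,\\ (W,W)&\text{for }0<y<\theta R/2,\\ (U+S,V-S)&\text{for }y>\theta R/2.\end{cases}$$
Take $\lambda=S/(S+N)$. Then $\lambda(U-\Phi)+(1-\lambda)U^*=U+\psi$, where $\psi$ is admissible in (3) and $|\psi|\le\lambda N=(1-\lambda)S$. The same applies to $\lambda(V+\Phi)+(1-\lambda)V^*$. Convexity of $I$, together with (3) and (4), gives
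$$I(U^*)+I(V^*)-I(U)-I(V)\ge-C\theta RS\ge-C\theta^2R^2.$$

Pass to a subsequence along which $q$ and the coordinate frames converge. Let $F(p)$ be the $\varphi$-energy of the plane $z=p\cdot x$ per unit $x$-area, in the limiting frame. It is strictly convex. By (P2), the normalized energies of $U,V,W$ have limiting densities $F(0)$, $F(q)$ and $F(q/2)$. By submodularity the two thin strips contribute $o(R^2)$. Dividing by $R^2$, we obtain
$$\frac\theta{32}\big(2F(q/2)-F(0)-F(q)\big)\ge-C\theta^2.$$
Since $q\ne0$, this is false for small $\theta$. ∎

## 5. Proofs of the theorems

By a diagonal argument, a blow-down of a blow-down of $E$ is a blow-down of $E$, and a blow-down of a blow-up of $E$ is a blow-up of $E$.

We also use an elementary fact. If a half-space through $0$ with outer normal $\nu'$ has $d_{1/5}(\nu,1)=0$, then $|\nu-\nu'|\le3/10$. For such vectors, $d_{1/2}(\nu',R)\le d_{1/5}(\nu,R)$ for every set.

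**Lemma 7.** *Let $E$ be a class A minimizer with $d=d_{1/5}(\nu,\infty)<\infty$. Then $E$ lies between two parallel half-spaces at distance at most $C_0(1+d)$.*

*Proof.* The blow-downs of $E$ are monotone. By Proposition 5, one of them is a half-space, say with normal $\nu'$. Along the corresponding radii $R_j$, Proposition 6 gives $d_\delta(\nu',R_j/10)\le C_0(1+d)$ for large $j$. Let $j\to\infty$, and then let $\delta\to0$. ∎

**Lemma 8.** *A class A minimizer $G$ of $P_\varphi$ with $\{z<0\}\subset G\subset\{z<1\}$ is a half-space.*

*Proof.* For $\eta>0$, let $G_\eta=G\cup\big(G+\{z<-\eta-|x|\}\big)$. This is a subminimizer. We say that $G$ has property $(*)$ if every $G_\eta$ is a minimizer, and the same holds after passing to the complement and reflecting $z$. Let $C_R=\{|x|<R\}\subset\mathbb R^3$. Comparison with a half-space gives
$$P_\varphi(G;C_R)\le\pi R^2\varphi(e_3)+CR.\tag{5}$$

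*Property $(*)$ implies that $G$ is a half-space.* Letting $\eta\to0$, we find that $G+\{z<-|x|\}$ is a minimizer. It is the subgraph of a bounded Lipschitz function, which is constant by Proposition 4. Hence the whole plane $\{z=\sup_Gz\}$ lies in $\partial G$. Likewise the plane $\{z=\inf_{G^c}z\}$ lies in $\partial G$. By (5) these planes coincide.

*Limits of $G$ at infinity have property $(*)$.* Subtract from $\varphi$ a supporting linear function at $e_3$. The resulting energy satisfies $\tilde P(G;C_R)\le CR$.

If $\tilde P(G;x+C_3)$ is small, then by compactness $G$ is within $\eta/2$ of a horizontal half-space in $x+C_2$. In that case $G_\eta=G$ on the vertical line through $x$. Therefore
$$|(G_\eta\setminus G)\cap C_R|\le C_\eta R.$$
So there are arbitrarily large $R$ for which the traces of $G$ and $G_\eta$ on $\partial C_R$ differ on a set of bounded area. For such $R$, and any competitor $G'$ of $G_\eta$ in $C_R$,
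$$P_\varphi(G_\eta;C_R)\le P_\varphi(G;C_R)+C'_\eta\le P_\varphi(G';C_R)+2C'_\eta.$$
Thus compact modifications lower the energy of $G_\eta$ by at most a fixed amount. Gains from disjointly supported modifications add, so the gain available outside $C_R$ tends to $0$ as $R\to\infty$.

It follows that if $G-x_j\to\hat G$ with $|x_j|\to\infty$, then $\hat G_\eta=\lim(G_\eta-x_j)$ is a minimizer. The same argument applies to the complement. Hence $\hat G$ has property $(*)$ and is a horizontal half-space.

*Conclusion.* Since all limits at infinity are horizontal half-spaces, $G_\eta\setminus G$ is bounded. Subminimality then shows that $G_\eta$ has no more energy than $G$, so it is a minimizer. The complement is treated in the same way. Thus $G$ has property $(*)$. ∎

**Lemma 9.** *For each $\eta>0$ there is $C_\eta\ge1$ with the following property. If $E$ is a class A minimizer, $T\ge C_\eta$ and $d_{1/10}(\nu,r+C_\eta T)\le T$, then $d_{1/5}(\nu,r)\le\eta T$.*

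*Proof.* A pair $X,Y$ violating the conclusion has $|X-Y|\le10T$. Take counterexamples with $C_\eta\to\infty$, and rescale by $T$ about $X$. By (P2), a limit $G$ is a class A minimizer of $P_\varphi$ with $d_{1/10}(\nu,\infty)\le1$ and $d_{1/5}(\nu,\infty)\ge\eta$. By Lemmas 7 and 8, applied in the medium (H), $G$ is a half-space. But for a half-space $d_{1/10}(\nu,\infty)$ is $0$ or $\infty$, a contradiction. ∎

**Lemma 10.** *For each $\varepsilon>0$ there is $\theta>0$ with the following property. Let $E$ be a minimizer in $B_R$ with $0\in\partial E$, $R\ge1/\theta$ and $d_{1/5}(\nu,R)\le\theta R$. Then $E$ is $\varepsilon$-flat in $B_\rho$ for some $\rho\in[\theta R,R]$, with a normal $\nu'$ such that $|\nu-\nu'|\le3/10$.*

*Proof.* Take counterexamples with $\theta\to0$. By (P2), a limit of $E/R$ is a minimizer $G$ of $P_\varphi$ in $B_1$ with $d_{1/5}(\nu,1)=0$. Its blow-ups at $0$ are monotone. By Proposition 5 one of them is a half-space, whose normal makes an angle at most $\arcsin(1/5)$ with $\nu$. So $G$ is $\varepsilon/2$-flat at some fixed scale, and the counterexamples are eventually $\varepsilon$-flat at that scale. ∎

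### Proof of Theorem A

Place the origin on $\partial E$. Take $\theta$ from Lemma 10 for $\varepsilon=\varepsilon(1/10)$, and put $\eta=\theta/(40C_0)$. Let $\varepsilon_1$ be small, and suppose that
$$R\ge1/\varepsilon_1,\qquad d:=d_{1/5}(\nu,R)\le\varepsilon_1R.\tag{6}$$
Lemma 10 and Proposition 6 give $\rho\in[\theta R,R]$ and $\nu'$ with
$$d_{1/10}(\nu',\rho/10)\le T:=\max\{C_\eta,\ C_0(1+d)\}.$$
For small $\varepsilon_1$ we have $C_\eta T\le\rho/20$. Put $R'=\rho/20$. Lemma 9 gives $d':=d_{1/5}(\nu',R')\le\eta T$. Hence
$$\frac{d'}{R'}\le\frac d{2R}+\frac{C_*}{R'},$$
where $C_*\ge1$ depends only on the medium.

Condition (6) persists as long as $R'\ge2C_*/\varepsilon_1$. Iterating, we obtain radii with $R_{i+1}/R_i\in[\theta/20,1/20]$, and normals $\nu_i$, such that
$$d_{1/5}(\nu_i,R_i)\le2^{-i}R_i+2C_*.$$

By the hypothesis and Proposition 5, some blow-down of $E$ is a half-space. So (6) holds for arbitrarily large starting radii. Fix $r\ge2C_*/\varepsilon_1$, and stop at the last index with $R_i\ge r$. Then $R_i\le20r/\theta$, and $i\to\infty$ as the starting radius tends to infinity. Thus $d_{1/5}(\nu_r,r)\le2C_*+1$ for some $\nu_r$.

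Let $r\to\infty$ along a sequence on which $\nu_r$ converges to some $\nu$. Then $d_{1/5}(\nu,\infty)\le2C_*+1$. Lemma 7 gives the theorem with $M=C_0(2C_*+2)$. In case (H), Lemma 8 shows that $E$ is a half-space. ∎

### Proof of Theorem B

After rescaling $u$ and $F$, we may assume $|\nabla u|\le1/100$. For $(p,\tau)\in\mathbb R^2\times\mathbb R$, define
$$\varphi(p,\tau)=\max_{|p_0|\le2,\ \sigma\in\partial F(p_0)}\big[\tau(F(p_0)-\sigma\cdot p_0)-\sigma\cdot p\big]+\big(|(p,\tau)|-\sqrt2\,\tau\big)_+.$$
Then $\varphi(-p,1)=F(p)$ for $|p|\le1$. Both terms are sublinear. Along non-radial segments, the first is strictly convex in the cone $\{|p|\le\tau\}$, and the second is strictly convex outside it. After adding a linear function, $\varphi$ is therefore a strictly convex integrand.

By convexity, $u$ minimizes $\int\varphi(-\nabla u,1)$. So its subgraph $E$ minimizes $P_\varphi$ in the cylinder over the disc; this is the standard consequence of Jensen's inequality in the vertical variable.

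Fix $\delta>0$, and centre balls at any point of the graph over the disc of radius $1/2$. We have $d_{1/5}(e_3,1/2)=0$. Apply Lemma 10 to a large dilate of $E$. It shows that $E$ is $\varepsilon(\delta)$-flat in some $B_\rho$ with $\rho\ge\theta/2$, with a normal $\nu'$ such that $|\nu'-e_3|\le3/10$. In particular $d_{1/2}(\nu',\rho)=0$.

Now apply Proposition 6 to $\Lambda E$, and let $\Lambda\to\infty$. We get $d_\delta(\nu',\rho/10)=0$. Thus
$$|(X-Y)\cdot\nu'|\le\delta|X-Y|\qquad\text{for all }X,Y\in\partial E\cap B_{\rho/10}.$$
So $\nabla u$ oscillates by at most $C\delta$ on the disc of radius $\theta/40$, where $\theta$ depends only on $\delta$, $F$ and $L$. This gives the modulus of continuity. Applying the argument in smaller discs gives $C^1$ regularity in the whole disc. ∎

## 6. Verification of (P2) and (P3)

### Known results used

For (L), we use the following.

* The rescaled energies $\Gamma$-converge to an anisotropic perimeter $P_\varphi$ [AmB, CT, CGN], and $\varphi$ is strictly convex [CGN].
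* Minimizers satisfy density estimates at all scales, and every half-space is within a uniform distance of a class A minimizer [CL].
* Minimizers in $\mathbb R^3$ have smooth boundaries [ASS].

For (N), we use the following results of [DNVV].

* The rescaled energies $\Gamma$-converge to some $P_\varphi$ (Theorem 1.13).
* Density estimates hold at small scales (Appendix B).
* For each $p$, the energy $e(v)([0,1)^3)$ has a minimizer $v_p$ among functions with $v+p\cdot X$ periodic. For every such minimizer with $p\neq0$, the superlevel sets are class A minimizers, and $\operatorname{osc}(v_p+p\cdot X)\le C|p|$ (Theorems 1.4, 1.9 and 1.10).

### Compactness and density estimates for (N)

Let $P_K(A)=\iint_{A\times A^c}K$, and let $\zeta$ be a mollifier supported in $B_1$. As in [AlB],
$$\|\nabla(1_A*\zeta)\|_{L^1}+\|1_A*\zeta-1_A\|_{L^1}\le CP_K(A),$$
and the same holds locally. Minimizers have energy at most $CR^2$ in $B_R$, so their rescalings are compact in $L^1_{\rm loc}$. The estimate also shows that $\varphi>0$ off the origin. With the Sobolev inequality, it gives $P_K(A)\ge c\min\{|A|,|A|^{2/3}\}$.

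Let $0\in\partial E$ and $\mathcal V(r)=|E\cap B_r|$. Comparison with $E\setminus B_r$ gives
$$P_K(E\cap B_r)\le4\iint_{(E\cap B_r)\times B_r^c}K.$$
Average over radii in $(r,r+1)$, and use $\int|h|K<\infty$ and the small-scale estimate. This gives $\mathcal V(r+1)-\mathcal V(r-2)\ge c\mathcal V(r)^{2/3}$ for $r\ge3$. Hence $\mathcal V(r)\ge cr^3$. The complement is treated in the same way.

In both media, the density estimates give Hausdorff convergence of the boundaries. Minimality of the limit and convergence of the energies follow from $\Gamma$-convergence in the usual way, by gluing a recovery sequence into $E_j$ across the boundary of a cube. The gluing error, averaged over the size of the cube, is bounded by a constant times the $L^1$ distance of the rescaled sets in the gluing region.

It remains to prove the uniqueness in (P3), and strict convexity for (N).

### A strong maximum principle

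Let $A,A'$ be nested class A minimizers, and let $S$ be the support of $1_A-1_{A'}$. We claim that $\partial A\setminus S$ is closed, and that in case (N) it lies at distance at least $\sqrt3$ from $S$.

For (L) this is the classical strong maximum principle. For (N), suppose that $X_0\in\partial A$ and $0<\operatorname{dist}(X_0,S)<\sqrt3$. In a small ball $B$ about $X_0$, the two sets agree, and
$$f(X)=\int_{A\triangle A'}K(X-Y)\,dY$$
is positive and Lipschitz.

Deform both sets by the flow of a field $\xi\in C_c^\infty(B;\mathbb R^3)$. Inside $B$, each energy is a fractional perimeter plus a volume term with a locally Lipschitz coefficient. The two coefficients differ by $\pm2f$. A change of variables shows that both first variations exist, and both vanish by minimality. Hence $\int_A\operatorname{div}(f\xi)=0$ for all such $\xi$. So $1_A$ is constant in $B$, a contradiction.

Thus $\partial A$ is the disjoint union of the closed sets $Z_1=\partial A\cap S$ and $Z_2=\partial A\setminus S$. The parts of the distribution $D1_A$ carried by $Z_1$ and $Z_2$ are curl free. Therefore
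$$1_A=\chi_1+\chi_2,\qquad\chi_i\text{ locally constant off }Z_i.\tag{7}$$
Moreover $e(1_A)=e(\chi_1)+e(\chi_2)$. In case (N), this is because no segment shorter than $\sqrt3$ meets both $Z_1$ and $Z_2$.

### Proof of (P3)

Suppose that $S$ is bounded and nonempty. Exchanging $A$ and $A'$ if necessary, we have $Z_1\neq\emptyset$. We may take $\chi_1$ compactly supported in (7). Then $\chi_2$ is a compact modification of $1_A$ with less energy. By the coarea formula, this contradicts the minimality of $A$. So the known planelike minimizers are barriers.

### Strict convexity for (N)

The coarea formula and the convergence of energies give $\varphi(p)=e(v_p)([0,1)^3)$. Suppose that $\varphi(p+q)=\varphi(p)+\varphi(q)$, with $p,q$ linearly independent. Then $v=v_p+v_q$ minimizes the cell problem for $p+q$, and $e(v)=e(v_p)+e(v_q)$. So the increments of $v_p$ and $v_q$ have a nonnegative product for almost all pairs at distance less than $\sqrt3$.

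Call a function *minimal* if no compactly supported perturbation lowers its energy. By the coarea formula, $v$ is minimal. If $f_1+f_2$ is minimal and $e(f_1+f_2)=e(f_1)+e(f_2)$, then $f_1$ is minimal by sublinearity. This shows first that
$$f_\varepsilon=\min\{(v_p)_+,\varepsilon\}+\min\{(v_q)_+,\varepsilon\}$$
is minimal, and then that $(f_\varepsilon-\varepsilon)_+/\varepsilon$ is minimal. Bounded $L^1_{\rm loc}$ limits of minimal functions are minimal, by Fatou's lemma and dominated convergence. Letting $\varepsilon\to0$, we see that $A'=\{v_p>0\}\cap\{v_q>0\}$ is a class A minimizer.

Apply (7) to $A=\{v_p>0\}\supset A'$. The boundary of $A$ lies in a slab orthogonal to $p$, and each $\chi_i$ is constant on either side of the slab. A line parallel to $p$ that crosses the slab where $q\cdot X\ll0$ misses $Z_1$. One that crosses where $q\cdot X\gg0$ misses $Z_2$. So each $\chi_i$ takes the same value on both sides, and so does $1_A$. This is absurd.

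Hence $\varphi$ is strictly convex. This completes the proof of (P2) and (P3). ∎
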